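\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\T}{\mathcal T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\D}{\mathcal D}
\newcommand{\m}{\mathfrak m}
\newcommand{\HC}{\boldsymbol{\nabla}}
\newcommand{\Zr}{Z^{\mathrm{reg}}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\supp}{supp}

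\begin{document}

\title[Stretch factors and the Hitchin--Witten Connection]{Faithfulness and stretch factors\\ for the Hitchin--Witten Connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the representations of the mapping class group defined by the Hitchin--Witten connection, which is the Hitchin connection of Chern--Simons theory with gauge group $SL(2,\bC)$. For surfaces of genus at least three, we prove that the representation is faithful at every level. We further prove that the spectral radius of a mapping class, acting on the states of Sobolev class $H^2$, is the square of its largest stretch factor. Both results follow from a description of the connection at high energy, where its parallel sections follow measured foliations and determine the Teichm\"uller metric.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that the monodromy of the Hitchin--Witten connection, at any single level, is faithful and determines the stretch factors of mapping classes. A Hitchin connection compares the quantizations of a symplectic manifold for different complex structures. It was found for moduli spaces of flat connections in \cite{H3,ADW}, and it was extended to rigid families by Andersen \cite{A3} and to weakly restricted families by Andersen and Rasmussen \cite{AR}. Much of its interest comes from the resulting representations of mapping class groups. For complex gauge groups the connection is due to Witten \cite{W}, and Andersen and Gammelgaard \cite{AG} proved that it is projectively flat.

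To state the results we need some notation. Let $\Sigma$ be a closed oriented surface of genus $g\geq3$, with Teichm\"uller space $\T$ and Teichm\"uller distance $d_\T$. Let $(M,\omega)$ be the moduli space of flat $SU(2)$-connections with holonomy $-1$ around a point of $\Sigma$. It is a compact, simply connected symplectic manifold with a prequantum line bundle $\mathcal L$, and each $\sigma\in\T$ makes it a K\"ahler manifold $M_\sigma$. We let $\Gamma$ be the image of the mapping class group of the punctured surface in $\Mod(\Sigma)\times\mathrm{Symp}(M)$. This is an extension of $\Mod(\Sigma)$ by the finite group $H^1(\Sigma,\mathbb Z/2)$.

We fix a level $t=k+is$, where $k$ is a positive integer and $s\in\bR$. The quantum space of the complex theory is the whole prequantum space $\cH=L^2(M,\mathcal L^k)$. After a normalization, which we recall in section \ref{sec:quant}, the Hitchin--Witten connection is a flat connection
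$$\HC_V=\nabla^T_V+iA(V)$$
in $\T\times C^\infty(M,\mathcal L^k)$. Here $\nabla^T$ is the trivial connection and $A(V)$ is a symmetric differential operator of order two. We write $H^2\subset\cH$ for the Sobolev space of order two.

\begin{definition}
A {\em state} is a section $u\in L^2_{\rm loc}(\T,\cH)$ with $\HC u=0$ in the sense of distributions. It is {\em regular} if $u\in L^2_{\rm loc}(\T,H^2)$. We denote the space of states by $Z$ and the subspace of regular states by $\Zr$.
\end{definition}

As a preliminary step we show in section \ref{sec:rep} that $Z$ is a Hilbert space, which is identified with $\cH$ by evaluation at almost every $\sigma$. It carries a projective unitary representation $\pi_t$ of $\Gamma$, the {\em quantum representation}. The subspace $\Zr$ is dense and invariant. It is a Hilbert space for the norm of $L^2(O,H^2)$, where $O\subset\T$ is any nonempty, relatively compact open set, and all these norms are equivalent.

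For $\varphi\in\Gamma$, let $\lambda(\varphi)$ be the largest stretch factor of a pseudo-Anosov piece in its Nielsen--Thurston decomposition, so that $\lambda(\varphi^n)=\lambda(\varphi)^n$ for $n\geq1$. We put $\lambda(\varphi)=1$ if there is no such piece. Our main result is the following.

\begin{theorem}[Faithfulness and stretch factors]\label{thm:main}
For every genus $g\geq3$ and every level $t$ the following holds.
\begin{enumerate}
\item The projective representation $\pi_t$ of $\Gamma$ is faithful.
\item For each $\sigma\in\T$ there is a constant $C$, such that the essential norm of $\pi_t(\varphi)$ on $\Zr$ satisfies
$$C^{-1}e^{2d_\T(\sigma,\varphi\sigma)}\leq\|\pi_t(\varphi)\|_{\rm ess}\leq Ce^{2d_\T(\sigma,\varphi\sigma)}\quad\text{for all }\varphi\in\Gamma.$$
\item The spectral radius of $\pi_t(\varphi)$ on $\Zr$ equals $\lambda(\varphi)^2$. In particular it exceeds one if and only if $\varphi$ has a pseudo-Anosov piece.
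\end{enumerate}
\end{theorem}

Let us compare this with the compact gauge group. There Dehn twists have finite order, so no single level is faithful. Andersen \cite{A1} and Freedman, Walker and Wang \cite{FWW} proved that all levels together are faithful modulo the centre, and by \cite{A2} they determine the Nielsen--Thurston type. Andersen, Masbaum and Ueno \cite{AMU} conjectured that a pseudo-Anosov piece is detected at each large level. They also asked whether stretch factors can be recovered from spectral radii, and they settled both questions for the four-holed sphere. See \cite{D} for recent progress in higher genus. Theorem \ref{thm:main} answers the corresponding questions for $SL(2,\bC)$, for all mapping classes and with no limit in the level. It does not imply the conjecture for $SU(2)$.

The monodromy of the Hitchin--Witten connection has been computed in genus one \cite{AM} (see also \cite{AMR}), where the operators are explicit. In higher genus, Andersen and Malus\`a \cite{AMa} studied the connection formally for large $s$, and Gaiotto and Teschner \cite{GT} have proposed a conjectural picture of the closely related theory at $k=0$. We know of no published result on the action of pseudo-Anosov classes in higher genus. The operators $A(V)$ are not elliptic, and formal flatness alone does not give any parallel sections, as Nelson's example \cite{N} shows. For this reason we include the construction of $\pi_t$.

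Theorem \ref{thm:main} is deduced from Theorem \ref{thm:high} in section \ref{sec:high}, which describes states of high energy. The symbols of the $A(V)$ are Hitchin's Hamiltonians, so such a state moves rapidly along the fibres of the Hitchin map and slowly in the space of quadratic differentials. We prove that, where the zeros are simple, the slow motion preserves the vertical measured foliation, and that the $L^1$-norm obeys Gardiner's variational formula everywhere. The classical counterpart, the conservation of real periods in the Whitham limit of isomonodromy, is well known (see e.g.\ \cite{Kr}). Our analytic tools are the defect measures of G\'erard and Tartar \cite{Ge,T}, and a Hardy inequality, which we use for self-adjointness in the spirit of Kalf and Walter \cite{KW}. The assumption $g\geq3$ is needed for this inequality.

\section{Quantization}\label{sec:quant}

In this section we recall the connection and compute its symbols. Throughout the paper $N=6g-6$, and $c,C$ denote positive constants, which may change from line to line.

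\subsection{The Hitchin--Witten Connection}

We use the notation of \cite{AR}. Let $\tilde g$ be the inverse of the K\"ahler metric of $M_\sigma$ and $F$ the Ricci potential with mean zero. For a real vector field $V=V'+V''$ on $\T$ we have $V'[\tilde g]=-G(V)$ and $V''[\tilde g]=-\bar G(V)$, where $G(V)$ is a holomorphic section of $S^2(T'M_\sigma)$. The connection of \cite{W,AG} is
$$\tilde\HC_V=\nabla^T_V+\frac1{2t}b(V)-\frac1{2\bar t}\bar b(V)+V[F],\qquad b(V)=\Delta_{G(V)}+2\nabla_{G(V)\cdot dF}-4V'[F],$$
where $\bar b(V)$ is formed in the same way from $\bar G(V)$ and $V''$. By \cite[Theorem 1.2]{AG} its curvature is a scalar two-form on $\T$.

The first two terms of $b(V)$ add up to $e^{-2F}\nabla_ue^{2F}G(V)^{uv}\nabla_v$. Hence $e^Fb(V)e^{-F}$ and $e^F\bar b(V)e^{-F}$ are formal adjoints in $\cH$, and $e^F\tilde\HC e^{-F}$ is formally unitary. Since $\T$ is contractible, we can make it flat by adding an imaginary one-form on $\T$. This defines $\HC=\nabla^T+iA$.

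Each $\varphi\in\Gamma$ lifts to $\mathcal L$, uniquely up to a phase, and the lift preserves $F$ and $\tilde\HC$. After multiplication by a function of modulus one on $\T$, again unique up to a phase, it preserves $\HC$. This gives the projective action $\pi_t$ on $Z$ and $\Zr$.

Let $e=\tilde g_\sigma(x,x)$, considered as a function of $(\sigma,x)\in\T\times T^*M$. The principal symbol of $\Delta_{G(V)}$ is $V'[e]$, so that of $A(V)$ is
\begin{equation}\label{eq:symbol}
p_V=\re(\zeta V'[e]),\qquad\zeta=-i/t.
\end{equation}
We regard $p$ as a one-form on $\T$ depending on $x$.

\subsection{Higgs Fields}

We view the points of $M$ as projectively flat unitary connections $d_E$, with fixed determinant, in a bundle $E\to\Sigma$ of rank two and degree one. Using $\omega$, a covector $x$ at $d_E$ is a class in $H^1(\Sigma,\mathfrak{su}(E))$. Its harmonic representative at $\sigma$ is $\Phi+\bar\Phi$, where $\Phi$ is a $d_E$-closed $(1,0)$-form, and the bar is the conjugation of $\mathfrak{sl}(E)$ which fixes $\mathfrak{su}(E)$. In this way $T^*M_\sigma$ is the open subset of the moduli space $\mathcal M$ of stable Higgs bundles $(E,\Phi)$ where $E$ is itself stable \cite{H1,H2}. The complex multiple $zx$ corresponds to $z\Phi$.

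Let $\Q\to\T$ be the bundle of holomorphic quadratic differentials and put $q(\sigma,x)=\det\Phi$. If $V$ is represented by the Beltrami differential $\mu$, then $V'[e]$ is a fixed nonzero multiple of $\int_\Sigma\mu q$. This is the first variation of the Dirichlet energy, and also Hitchin's formula for $G(V)$ \cite{H3}. We may therefore identify $\Q$ with the holomorphic cotangent bundle of $\T$ in such a way that $q=\partial e$.

\begin{lemma}\label{lem:types}
Trivialize $\Q$ by holomorphic coordinates on $\T$, and let $V$ be a constant real vector field. Then
$$p(x)=\re\big(\zeta^{-1}q(\zeta x)\big)\quad\text{and}\quad(d_\T\, p_V)(x)=\re\big(\zeta^{-1}V[q](\zeta x)\big),$$
where the exterior derivative $d_\T$ and the derivative $V[q]$ are taken with the point of $T^*M$ fixed.
\end{lemma}

\begin{proof}
The first equation is \eqref{eq:symbol}. Let $W$ be another constant field. The family $J$ of complex structures is holomorphic, so $W'[J]$ vanishes on $T'M$, and differentiation along $W'$ preserves sections of $T'M$. Hence $W'V'[\tilde g]$ has type $(2,0)$. The tensor $V''W'[\tilde g]=-V''[G(W)]=-W'[\bar G(V)]$ has no $(0,2)$-part by the first expression and no $(2,0)$-part by the second. Therefore
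$$V[q](\zeta x)(W')=\zeta^2\,V'W'[e](x)+|\zeta|^2\,V''W'[e](x).$$
We divide by $\zeta$ and take real parts. After conjugating the last term we get $\re(\zeta\,WV'[e])=W[p_V]$.
\end{proof}

\section{The Hitchin Flows}

We fix $\sigma$ and let $K$ be the canonical bundle of $\Sigma$. The vector group $H^1(K^{-1})$ acts holomorphically on $\mathcal M$ by
$$(\bar\partial_E,\Phi)\cdot[\mu]=(\bar\partial_E+\mu\Phi,\Phi).$$
We call the generating vector fields $X_\mu$ the {\em Hitchin fields}. They preserve $q$, and on $T^*M$ they are precisely the Hamiltonian vector fields of the functions $p_V$ \cite{H1,H2}. They raise the degree of homogeneous functions by one, and they are permuted by the maps $x\mapsto zx$. They are not complete on $T^*M$, since $E$ can become unstable.

\subsection{The Nilpotent Cone}

Let $\cN\subset T^*M\setminus0$ be the set where $q=0$. We fix a real basis $H_1,\dots,H_N$ of the Hitchin fields and use it to identify $H^1(K^{-1})$ with $\bR^N$.

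\begin{lemma}\label{lem:volume}
For compact $\mathcal C\subset\cN$ there is a constant $C$, such that for all $y\in\cN$ and $T\geq1$ the set $\{w:|w|\leq T,\ y\cdot w\in\mathcal C\}$ has volume at most $CT^{N-6}$.
\end{lemma}

\begin{proof}
Let $(E,\Phi)\in\cN$, let $\ell\subset E$ be the line subbundle annihilated by $\Phi$, and put $L=\mathrm{Hom}(E/\ell,\ell)$. Stability gives $\deg L<0$, so $h^1(L)\geq g$. The nonzero map $\Phi\colon K^{-1}\to L$ has torsion cokernel and is therefore onto on $H^1$. The action of $w$ adds $w\Phi$ to the extension class of $E$ in $H^1(L)$. An isomorphism between $(E,\Phi)\cdot w$ and $(E,\Phi)$ acts by the same constant on $\ell$ and $E/\ell$, since it commutes with $\Phi$, so it exists only if $w\Phi=0$. Thus every orbit through $\cN$ has complex dimension at least $g\geq3$.

After dividing $\mathcal C$ into finitely many pieces, we can therefore find a complex three-dimensional subspace $W\subset H^1(K^{-1})$ and a rational map $f\colon\mathcal M\dashrightarrow\bC^3$, regular near $\mathcal C$, whose Jacobian along the action of $W$ does not vanish on $\mathcal C$. On the subvariety $\{q=0\}$ of $\mathcal M$ the action is algebraic, because a \v Cech cocycle $w$ acts by regluing $E$ with $1+w\Phi$. The number of isolated points in a fibre of $(y',w)\mapsto(y',f(y'\cdot w))$, where $q(y')=0$ and $w\in W$, is thus bounded. By the area formula, $\{w\in W:y'\cdot w\in\mathcal C\}$ has volume bounded independently of $y'$. Integration over the orthogonal complement of $W$ gives the lemma.
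\end{proof}

\begin{proposition}\label{pro:weight}
There is a smooth positive function $\rho$ on $T^*M\setminus0$, homogeneous of degree one, such that $\sum_jH_j^2(\rho^2)<0$ on $\cN$.
\end{proposition}

\begin{proof}
Write $\Delta_H=\sum H_j^2$. Choose $\psi\in C_c^\infty(T^*M\setminus0)$, nonnegative and positive on the unit sphere bundle, and extend it by zero to $\mathcal M$. Let $\beta\colon\bR\to[0,1]$ be smooth, equal to one on $[0,\frac12]$ and zero on $[1,\infty)$. With $c_N|w|^{2-N}$ the Newton kernel, we put
$$f(y)=c_N\int|w|^{2-N}\beta(|w|/T)\,\psi(y\cdot w)\,dw.$$
Then $\Delta_Hf=-\psi+\int k_T(w)\psi(y\cdot w)dw$, where $|k_T|\leq CT^{-N}$ and $k_T=0$ for $|w|\geq T$. By lemma \ref{lem:volume}, $\Delta_Hf\leq-\psi+CT^{-6}$ on $\cN$. The functions $H_j|y|^{-1}$ are bounded, so $f(y)=0$ for $|y|\leq c/T$. Moreover $f$ and $H_jf$ are bounded by a constant $C_T$.

Let $f_1=\beta(|y|/T_1)f$ with $T_1$ large. The derivatives of this cutoff contribute at most $C_TT_1^2$ to $\Delta_Hf_1$, and only where $T_1/2\leq|y|\leq T_1$. We define
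$$\rho(y)^2=\int_0^\infty f_1(ry)\,r^{-3}dr,$$
which is smooth, positive and homogeneous of degree two. For $y\in\cN$ with $|y|=1$ we get
$$\Delta_H\rho^2(y)=\int_0^\infty(\Delta_Hf_1)(ry)\,r^{-5}dr\leq-c+CT^{-2}+C_TT_1^{-2}.$$
This is negative if we choose first $T$ and then $T_1$ large.
\end{proof}

\subsection{The Variation of Periods}

For $q\neq0$, let $\tilde\Sigma\to\Sigma$ be the smooth, possibly disconnected, branched double cover on which $\alpha=\sqrt q$ is a holomorphic one-form. We put $\|q\|=\int_\Sigma|q|$. Let $V\in T_\sigma\T$ be represented by a smooth $\mu$. A dot will denote the derivative at $r=0$ along the complex structures with Beltrami coefficient $r\mu$, keeping $x\in T^*M$ fixed. The next lemma says that $\re\dot\alpha$ is a derivative along a Hitchin flow, up to an exact form.

\begin{lemma}\label{lem:average}
To each $x$ with $q(x)\neq0$ one can attach a real one-form $a_x$ on $\tilde\Sigma$, defined away from the zeros of $q$ and unchanged by scaling $x$, such that
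\begin{equation}\label{eq:a}
\int_{\tilde\Sigma}|\alpha||a_x|\leq C|x|\qquad\text{and}\qquad X_{i\mu}a_x\in-\re\dot\alpha+dC^\infty(\tilde\Sigma).
\end{equation}
The constant is locally uniform in $\sigma$. Furthermore
\begin{equation}\label{eq:norm}
V\big[\|q\|\big]=-2\re\int_\Sigma\mu q+X_{i\mu}\int_{\tilde\Sigma}\im\alpha\wedge a_x.
\end{equation}
\end{lemma}

\begin{proof}
The eigenlines of $\Phi$ for the eigenvalues $\pm i\alpha$ extend to holomorphic line subbundles $\ell_\pm$ of the pullback $\tilde E$ of $E$ to $\tilde\Sigma$. Away from the zeros, $\Pi=\frac12(1+\Phi/i\alpha)$ is the projection on $\ell_+$ along $\ell_-$. For a local frame $v$ of $\ell_+$ we write $\Pi d_Ev=\vartheta v$ and define
$$a_x=\re\vartheta-d\log|v|.$$
This does not depend on $v$, and it would vanish if $\Pi$ were the orthogonal projection. So $|\alpha||a_x|\leq C|\Phi||B|$, where $B$ is the second fundamental form of $\ell_+$. Since $d_E$ is projectively flat, the Chern--Weil formula shows that $\|B\|_{L^2}^2$ is a fixed multiple of $\deg\tilde E-2\deg\ell_+$. The covering involution gives $\deg\ell_+=\deg\ell_-$, and $\Phi+i\alpha$ is a generically nonzero map $\tilde E/\ell_-\to\ell_+\otimes K$. Hence $\deg\tilde E-2\deg\ell_+\leq4g-4$, and the Cauchy--Schwarz inequality gives the bound in \eqref{eq:a}.

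Along the flow $(\bar\partial_E+ir\mu\Phi,\Phi)$ the field $\Phi$ is fixed, and so are $\Pi$ and $v$. The Narasimhan--Seshadri metric and its connection vary. The derivative $\eta$ of this connection is $d_E$-closed and has $(0,1)$-part $i\mu\Phi$. Its cohomology class is real, since the connections are gauge equivalent to unitary ones. The form $i\dot\Phi$ has the same three properties, the last because the class of $\Phi+\bar\Phi$ is fixed. Their difference is a closed $(1,0)$-form with real class, so $\eta=i\dot\Phi$. We conclude that
$$X_{i\mu}\vartheta=\tr(\Pi\eta)=i\tr(\Pi\dot\Phi)=-\dot\alpha.$$
Since $X_{i\mu}\log|v|$ is a smooth function on all of $\tilde\Sigma$, this proves \eqref{eq:a}.

Finally we differentiate $\|q\|=\frac12\int_{\tilde\Sigma}\re\alpha\wedge\im\alpha$ under the integral sign, which is allowed as $|\alpha||\dot\alpha|$ is bounded. We get
\begin{equation}\label{eq:gard}
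V\big[\|q\|\big]=\frac12\im\int_{\tilde\Sigma}\alpha\wedge\dot\alpha-\int_{\tilde\Sigma}\im\alpha\wedge\re\dot\alpha.
\end{equation}
The $(0,1)$-part of $\dot\alpha$ is $\mu\alpha$, so the first term is $-2\re\int\mu q$. The form $\im\alpha$ is closed and fixed by the flow, and $|\alpha||\Pi|$ is bounded, so \eqref{eq:a} identifies the second term.
\end{proof}

\section{The Quantum Representation}\label{sec:rep}

In this section we construct the Hilbert spaces $Z$ and $\Zr$. We choose a diffeomorphism $\T\cong\bR^N$ with coordinates $\tau_j$, and we write $\HC_j=\partial_j+iA_j$ for the components of $\HC$. Flatness means that
\begin{equation}\label{eq:flat}
[\HC_k,A_j]=\partial_kA_j+i[A_k,A_j]=\partial_jA_k.
\end{equation}
Let $p_j$ be the symbol of $A_j$ and $H_j$ its Hamiltonian vector field. If $B$ is a smooth family of pseudodifferential operators on $M$, of order $d$ and with principal symbol $b$, then $[\HC_j,B]$ has order $d+1$ and symbol $H_jb$. We choose Hermitian matrices with $\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}$ and form the skew-symmetric operator
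$$\D=\sum\gamma_j\HC_j$$
on spinor valued sections. Ordinary sections are included by tensoring with a fixed unit spinor. Norms are $L^2$-norms in all variables, unless we say otherwise.

\subsection{Local Estimates}

We work near a given point of $\T$. Let $\rho$ be the function of proposition \ref{pro:weight} at this point, and let $R\geq1$ be a self-adjoint pseudodifferential operator on $M$ with symbol $\rho$, independent of $\tau$. Put $y_j=H_j\log\rho$. Since $\sum H_j^2\rho^2=2\rho^2\sum(H_jy_j+2y_j^2)$ and $\cN=\{p=0\}$, compactness gives
\begin{equation}\label{eq:symb}
-\sum(H_jy_j+2y_j^2)+C\rho^{-2}|p|^2\geq c\rho^2
\end{equation}
for $\tau$ in a small ball $O'$.

We embed $O'$ in a flat torus $\bT$ and replace $A_j$ by $\theta A_j$, where $\theta\in C_c^\infty(O')$ equals one near the closure of a smaller ball $O$. We choose $\beta\in C^\infty(\bT)$ with $\beta=0$ on $O$ and $\beta=1$ on $\supp(1-\theta)$. Then \eqref{eq:symb} holds on all of $\bT$ after adding $C\beta^2\rho^2$ on the left. By \eqref{eq:flat} the commutators $[\HC_j,\HC_k]$ now have order two, and they are supported where $\beta=1$.

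Let $\Lambda=(1-\sum\partial_j^2)^{1/2}$ on $\bT$. It commutes with $R$, and expansion in Fourier series shows that its commutator with a smooth family of bounded operators on $\cH$ is bounded. Let $Y_j$ be symmetric operators with symbols $y_j$, and put $Y=\sum\gamma_jY_j$.

\begin{lemma}[Hardy inequality]\label{lem:hardy}
If $Rv$, $\Lambda R^{-1}v$ and $\D v$ lie in $L^2(\bT\times M)$, then
$$\|\D v\|^2\geq\|Yv\|^2+c\|Rv\|^2-C\|\Lambda^{1/2}v\|^2-C\|\beta Rv\|^2.$$
\end{lemma}

\begin{proof}
Assume first that $v$ is smooth. We have
$$0\leq\sum\|(\HC_j-Y_j)v\|^2=\|\HC v\|^2+\sum\ip{(Y_j^2+[\HC_j,Y_j])v,v}.$$
So \eqref{eq:symb} and G{\aa}rding's inequality give
$$\|\HC v\|^2\geq\|Yv\|^2+c\|Rv\|^2-C\Big(\sum\|R^{-1}A_jv\|^2+\|\beta Rv\|^2+\|v\|^2\Big).$$
Since $iA_j=\HC_j-\partial_j$ and $R^{-2}A_j$ is a smooth family of bounded operators,
$$\|R^{-1}A_jv\|^2=\ip{A_jv,R^{-2}A_jv}\leq\delta\|\HC v\|^2+C_\delta\|\Lambda^{1/2}v\|^2.$$
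We take $\delta$ small, using $\|Yv\|\leq C\|Rv\|$, and conclude by $\|\D v\|^2\geq\|\HC v\|^2-C\|\beta Rv\|^2$.

In general we replace $v$ by $e^{-\delta R}v$. This is of class $H^1$ in $\tau$ with values in every Sobolev space of $M$, so the inequality holds for it by density. The operators $[\D,e^{-\delta R}]R^{-1}$ tend strongly to zero by Friedrichs' lemma, and $\|\Lambda^{1/2}v\|^2\leq\|Rv\|\|\Lambda R^{-1}v\|$. So we can let $\delta\to0$.
\end{proof}

We put $\Theta=R+\kappa\Lambda$ and $S=m(m+\Theta)^{-1}$, where $\kappa\in(0,1)$ is fixed in the next proof and $m\geq1$. All constants below are independent of $m$. Since $[\HC_j,\Theta]R^{-2}$ is bounded, we have
\begin{equation}\label{eq:comm}
m\|[\HC_j,S]u\|=\|S[\HC_j,\Theta]Su\|\leq C\|R^2Su\|.
\end{equation}

\begin{lemma}\label{lem:basic}
Let $u\in L^2$ have compact support in $O$, and assume that $\D u\in L^2$. Then
\begin{equation}\label{eq:basic}
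\|R^2Su\|\leq C(\|RS\D u\|+\|\Lambda Su\|),
\end{equation}
and $u$ is a limit, in the graph norm of $\D$, of smooth sections supported in $O$. If also $\D^2u\in L^2$, then
\begin{equation}\label{eq:rellich}
\|R^2Su\|\leq C(\|u\|+\|\D u\|+\|\D^2u\|+\|\Lambda Su\|).
\end{equation}
\end{lemma}

\begin{proof}
For $\epsilon>0$, let $P_1=\epsilon R$, $P_2=(m+\kappa\Lambda)R^{-1}$ and $P=1+P_1+P_2$. We put $v=P^{-1}u$, so that $Rv$ and $\Lambda R^{-1}v$ lie in $L^2$, and $P\D v=\D u-[\D,P]v$. We have $[\D,R^{\pm1}]=\pm R^{\pm1}(Y+B_\pm)$ with $B_\pm$ bounded. Therefore
$$[\D,P]=(P_1-P_2)Y+P_1B_+-P_2B_-+\kappa[\D,\Lambda]R^{-1}.$$
The operators $P_1$ and $P_2$ are positive and commute, so $P^{-1}(P_1-P_2)$, $P^{-1}P_i$ and $P^{-1}$ have norm at most one. This gives
$$\|\D v\|\leq\|Yv\|+\|P^{-1}\D u\|+C\kappa\|Rv\|+C\|v\|.$$
Since $\beta u=0$, we also have $\beta v=\kappa P^{-1}R^{-1}[\Lambda,\beta]v$ and hence $\|\beta Rv\|\leq C\|v\|$. When we insert this in lemma \ref{lem:hardy}, the terms $\|Yv\|^2$ cancel. We fix $\kappa$ small, use $\|v\|^2\leq\|\Lambda^{1/2}v\|^2\leq\|Rv\|\|\Lambda R^{-1}v\|$, and obtain
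$$\|Rv\|\leq C(\|P^{-1}\D u\|+\|\Lambda R^{-1}v\|).$$
As $\epsilon\to0$ the operators $mP^{-1}$ increase to $RS$, which proves \eqref{eq:basic}.

Since $\Theta S=m(1-S)$, the estimates \eqref{eq:comm} and \eqref{eq:basic} give
\begin{equation}\label{eq:fried}
\|[\D,S]u\|\leq C(\|(1-S)\D u\|+\|(1-S)u\|).
\end{equation}
Thus $Su\to u$ in the graph norm as $m\to\infty$. Each $Su$ lies in $H^1(\bT,\cH)\cap L^2(\bT,H^2)$, where smooth sections are dense. Multiplication by a cutoff in $\tau$ gives the second claim.

For \eqref{eq:rellich}, write $r=\|R^2Su\|$, $n=\|u\|+\|\D u\|+\|\D^2u\|$ and $w=\D u$. By \eqref{eq:fried} for $w$ we have $\|\D Sw\|\leq Cn$, and $\beta Sw=\kappa(m+\Theta)^{-1}[\Lambda,\beta]Sw$ gives $\|\beta RSw\|\leq Cn$. So lemma \ref{lem:hardy} shows that
$$\|RSw\|^2\leq Cn^2+C\ip{\Theta S^2w,w}.$$
Using $\Theta S^2=m(S-S^2)$ and \eqref{eq:comm}, we get
$$\ip{\Theta S^2w,w}=-\ip{\Theta S^2u,\D w}-\ip{[\D,\Theta S^2]u,w}\leq Cn(r+\|\Lambda Su\|).$$
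We insert this in \eqref{eq:basic} and absorb the term $(nr)^{1/2}$.
\end{proof}

\subsection{Parallel Sections}

We return to the unmodified operators on $\bR^N\times M$. Let $\cW$ be the completion of $C_c^\infty$ in the norm $\|v\|+\|\HC v\|$.

\begin{proposition}\label{pro:integrate}
There are a Hilbert space $\mathcal K$ and a measurable family of unitary maps $\Xi(\tau)\colon\cH\to\mathcal K$, defined for almost all $\tau$, which carry $\cW$ onto $H^1(\bR^N,\mathcal K)$ and $\HC_j$ to $\partial_j$. Every $v\in L^2$ with $\HC v\in L^2$ lies in $\cW$, and the states are precisely the sections $\Xi(\tau)^{-1}u$ with $u\in\mathcal K$.
\end{proposition}

\begin{proof}
Using the cutoffs $\chi(\tau/n)$, a partition of unity and lemma \ref{lem:basic}, we see that the minimal and maximal domains of $\D$ agree. So the closure of $\D$ is skew-adjoint. Flatness gives $\|\D v\|=\|\HC v\|$ on $C_c^\infty$. Hence the domain of $\D$ is $\cW$ tensored with the spinors, and $-\D^2=\Delta\otimes1$, where $\Delta$ is the operator of the form $\|\HC v\|^2$ on $\cW$.

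The spectral projections of $\Delta$ therefore commute both with $\D$ and with the $\gamma_j$, and so with $\HC_j=\frac12(\gamma_j\D+\D\gamma_j)$. On each spectral subspace where $\Delta$ is bounded, the $\HC_j$ are bounded, skew-adjoint and commuting. Thus $U(a)=\exp(\sum a_j\HC_j)$ defines a unitary representation of $\bR^N$, whose generators have joint domain $\cW$.

For $v\in\cW$ and $a,b\in\bR^N$, the vector $U(-ra)e^{ib\cdot(\tau+ra)}U(ra)v$ has derivative zero in $r$. So $U(a)$ and $e^{ib\cdot\tau}$ satisfy the Weyl relations. The Stone--von Neumann theorem gives a unitary map onto some $L^2(\bR^N,\mathcal K)$, which carries $U(a)$ to translation by $a$. It commutes with functions of $\tau$ and is therefore given by a family $\Xi(\tau)$. The description of the states follows by considering $\chi u$ for $\chi\in C_c^\infty(\bR^N)$.
\end{proof}

We identify $Z$ with $\mathcal K$. The norm $\|u\|$ of a state is thus the almost everywhere constant value of $\|u(\tau)\|$, and $\pi_t$ is unitary.

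\subsection{Regular States}

Let $\cY$ be the space of compactly supported sections $f$, such that $f$, $\HC_jf$, $\HC_j\HC_kf$ and $\partial_jf$ lie in $L^2$, and let $\|f\|_\cY$ be the sum of these norms. From now on $R\geq1$ is any fixed self-adjoint elliptic operator of order one on $M$, with symbol $\rho$.

\begin{lemma}\label{lem:translate}
We have $\|R^2U(a)f\|\leq C\|f\|_\cY$ for $f\in\cY$, where $C$ is uniform as long as $a$ and the support of $f$ stay in bounded sets.
\end{lemma}

\begin{proof}
For $a=0$ this follows from \eqref{eq:rellich} with $m\to\infty$ and a partition of unity. So it is enough to show that $\|U(a)f\|_\cY\leq C\|f\|_\cY$. By a partition of unity and the group law, we may assume that $u=U(ra)f$ is supported in one of the balls $O$ for $0\leq r\leq1$. The norms of $u$, $\HC u$ and $\HC\HC u$ do not depend on $r$. The section $z=\Theta Su=m(u-Su)$ is a limit of smooth sections in the norm $\|z\|+\|\HC z\|$, so $\re\ip{\HC_jz,z}=0$. Hence \eqref{eq:comm} and \eqref{eq:rellich} give
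$$\frac d{dr}\|z\|^2=-2\sum a_j\re\ip{[\HC_j,\Theta S]u,z}\leq C(\|f\|_\cY^2+\|z\|^2).$$
At $r=0$ we have $\|z\|\leq C\|f\|_\cY$. We apply Gronwall's lemma and let $m\to\infty$.
\end{proof}

Let $[v]_\epsilon$ denote the quadratic mean of $\|v(\tau)\|$ over the ball $B_\epsilon$ of radius $\epsilon$ around a fixed point.

\begin{proposition}\label{pro:regular}
The space $\Zr$ is dense in $Z$. The norms of $L^2(O,H^2)$ and $H^1(O,\cH)$, for all nonempty, relatively compact open sets $O\subset\T$, are equivalent on it. They make $\Zr$ a Hilbert space, which embeds compactly in $Z$. For $u\in\Zr$ and $0<\epsilon\leq1$ we have
\begin{equation}\label{eq:local}
[R^2u]_{2\epsilon}\leq C(\epsilon^{-2}\|u\|+[\partial u]_\epsilon).
\end{equation}
\end{proposition}

\begin{proof}
For $f\in C_c^\infty$ the section $\int U(a)f\,da$ is the state $\int\Xi(\tau)f(\tau)d\tau$. These states are dense, and they are regular by lemma \ref{lem:translate}. A state satisfies $\partial_ju=-iA_ju$, so the first norm dominates the second. Conversely $U(a)(\chi u)=\chi(\cdot+a)u$ for $\chi\in C_c^\infty(O)$. So lemma \ref{lem:translate} bounds $R^2u$ on any compact set by the norm of $H^1(O,\cH)$. If we take $\chi$ to be a standard cutoff on $B_\epsilon$ and cover $B_{2\epsilon}$ by a bounded number of translates of $B_{\epsilon/2}$, we get \eqref{eq:local}. Completeness is clear, and compactness is Rellich's theorem.
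\end{proof}

In particular each $\pi_t(\varphi)$ is bounded on $\Zr$.

\section{States of High Energy}\label{sec:high}

In this section $\tau_j$ are the real and imaginary parts of global holomorphic coordinates on $\T$, and we consider a sequence $u_n$ which tends weakly to zero in $\Zr$. Then $Ru_n\to0$ in $L^2_{\rm loc}$, while $R^2u_n$ is bounded. All test functions below have compact support in the direction of $\T$.

\subsection{Defect Measures}

We pass to a subsequence such that
$$\m(a)=\lim_n\int\ip{\Op(a)u_n,u_n}\,d\tau$$
exists for all smooth $a$ on $\T\times(T^*M\setminus0)$ which are homogeneous of degree four. Here $\Op(a)$ is any family of operators on $M$ with principal symbol $a$. By G{\aa}rding's inequality, $\m$ is a positive Radon measure on the sphere bundle $\{\rho=1\}$, the {\em defect measure} \cite{Ge,T}. The next two lemmas describe the fast and the slow motion.

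\begin{lemma}\label{lem:fast}
Let $X$ be a Hitchin field depending smoothly on $\tau$. Let $a$ be a Borel function, homogeneous of degree three and of class $C^1$ along the trajectories of $X$. If $a$ and $Xa$ are bounded on the sphere bundle, then $\m(Xa)=0$.
\end{lemma}

\begin{proof}
If $a$ is smooth and $B=\Op(a)$, then $\ip{[\HC_j,Be^{-\delta R}]u_n,u_n}=0$. These commutators are bounded as operators of order four. We let $\delta\to0$ and then $n\to\infty$ and get $\m(H_ja)=0$. Hence $\m(Xa)=0$ for smooth $a$.

On the sphere bundle, $X$ acts on functions of degree three as a complete vector field plus a smooth function. It thus generates a group of weighted composition operators. This group preserves $\m$ on smooth functions, and therefore on bounded Borel functions. We differentiate using dominated convergence.
\end{proof}

\begin{lemma}\label{lem:slow}
Let $\Psi$ be a $C^1$-function on $\Q$, homogeneous of degree two, and let $V$ be a constant vector field. Then $\m\big(V[\Psi\circ q](\zeta x)\big)=0$.
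\end{lemma}

\begin{proof}
Let $V=\partial_j$. We write $\Psi$ in the fibre coordinate $\eta=-\re(\zeta^{-1}q)$. By linearity and approximation we may assume that $\Psi=\chi(\tau)f(\eta)$, with $\chi$ and $f$ real and smooth for $\eta\neq0$. Put $f_k=\partial f/\partial\eta_k$. By lemma \ref{lem:types} we must show that
\begin{equation}\label{eq:slow}
\m\big((\partial_j\chi)f(-p)\big)=\sum_k\m\big(\chi f_k(-p)\,\partial_kp_j\big).
\end{equation}
Let $D_k=-i\partial_k$, and let $\theta\in C_c^\infty(\T)$ equal one near $\supp\chi$. We cut off the $A_k$ outside a neighbourhood of $\supp\theta$ and work on $\bR^N$.

We first claim that for $h$ continuous and homogeneous of degree one, and for a family $B$ of order two with real symbol $b$, supported in $\supp\chi$,
\begin{equation}\label{eq:mult}
\ip{h(D)\theta u_n,Bu_n}\to\m(h(-p)b).
\end{equation}
Put $w_n=R^2\theta u_n$, $\hat D=R^{-2}D$ and $z=-p/\rho^2$, so that $h(D)\theta u_n=h(\hat D)w_n$. Since $D_ku_n=-A_ku_n$, we have
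$$\hat D_k\Op(a)w_n=\Op(z_ka)w_n+o(1)$$
in $L^2$, for smooth $a$ of degree zero. Replacing $a$ by $a/(z_k\pm i)$, we get the corresponding relation for the resolvents of the commuting self-adjoint operators $\hat D_k$. By the Stone--Weierstrass theorem we may therefore replace $h_0(\hat D)$ by the symbol $h_0(z)$ in the limit of $\ip{h_0(\hat D)\Op(a)w_n,\Op(a')w_n}$, for every continuous $h_0$ with a limit at infinity. If $h_1$ is compactly supported and equal to one on the bounded range of $z$, this shows that $(1-h_1)(\hat D)w_n$ and $(1-h_1)(\hat D)\hat D_kw_n$ tend to zero. So we may replace $h$ by $h_1h$, and \eqref{eq:mult} follows.

Now let $f^\delta(\eta)=f(\eta)\beta(\delta\eta)$, where $\beta\in C_c^\infty$ equals one near zero. These functions have uniformly bounded second derivatives. Taylor's formula, applied after Fourier transformation in $\tau$, thus gives
$$i[A_j,f^\delta(D)]=-\sum_k(\partial_kA_j)f^\delta_k(D)+B_\delta R^2$$
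with $B_\delta$ uniformly bounded. We insert this in the identity
$$\ip{\HC_jf^\delta(D)\theta u_n,\chi u_n}=-\ip{f^\delta(D)\theta u_n,(\partial_j\chi)u_n}.$$
The term with $B_\delta$ tends to zero uniformly in $\delta$, because $u_n\to0$ in $Z$. So does the term where $\HC_j$ falls on $\theta$, since $\chi f^\delta(D)(\partial_j\theta)u_n=[\chi,f^\delta(D)](\partial_j\theta)u_n$ is bounded in $L^2$. We let $\delta\to0$ and use $f=\frac12\sum\eta_kf_k$, which leaves
$$\frac12\sum_k\ip{f_k(D)\theta u_n,-(\partial_j\chi)A_ku_n}=\sum_k\ip{f_k(D)\theta u_n,\chi(\partial_kA_j)u_n}+o(1).$$
By \eqref{eq:mult} the limit of this equation is \eqref{eq:slow}.
\end{proof}

\begin{definition}
The {\em limit measure} $\nu$ of the sequence is given by $\nu(\Psi)=\m\big(\Psi(q(\zeta x))\big)$, for continuous functions $\Psi$ on $\Q$ which are homogeneous of degree two. The {\em energy density} $\cE$ is the measure $\chi\mapsto\nu(\chi\|q\|^2)$ on $\T$.
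\end{definition}

\subsection{Measured Foliations}

We need the following facts from Teichm\"uller theory. Each $q\neq0$ has a vertical measured foliation with transverse measure $|\re\sqrt q|$. By Hubbard and Masur \cite{HM}, each measured foliation $\cF$ is the vertical foliation of a unique $q_\cF(\sigma)\in\Q_\sigma$, and $(\sigma,\cF)\mapsto q_\cF(\sigma)$ is a homeomorphism onto $\Q\setminus0$. The extremal length of $\cF$ is $\Ext_\sigma(\cF)=\|q_\cF(\sigma)\|$, and Kerckhoff \cite{Ke} proved that
\begin{equation}\label{eq:ker}
e^{2d_\T(\sigma,\sigma')}=\sup_\cF\frac{\Ext_{\sigma'}(\cF)}{\Ext_\sigma(\cF)}.
\end{equation}
The function $\|q\|$ is $C^1$ on $\Q\setminus0$, and $d_\T$ is the length metric of the norm on $T\T$ which is dual to it under the pairing $\re\int\mu q$ \cite{R}.

Let $\Q^\circ$ be the set of differentials with simple zeros. On $\Q^\circ$, let $I$ be the vector of periods of $\re\alpha$ over a basis of the anti-invariant homology of $\tilde\Sigma$. Then $(\tau,I)$ are local coordinates. Indeed, a variation $\dot q$ within a fibre changes $\alpha$ by $\dot q/2\alpha$, which is an arbitrary anti-invariant holomorphic form, and such forms correspond bijectively to their real periods.

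We call $\cF$ {\em generic} if its singularities are three-pronged and it has no saddle connections. Generic foliations are dense. They admit no Whitehead moves, so the vertical foliations of the $q_\cF(\sigma)$ are all isotopic. Hence $q_\cF$ takes values in $\Q^\circ$, and $I$ is locally constant along it. In particular $q_\cF$ is smooth, and the computation \eqref{eq:gard} along $q_\cF$ gives Gardiner's formula \cite{Ga}
\begin{equation}\label{eq:gardiner}
V[\Ext(\cF)]=-2\re\int\mu_Vq_\cF,
\end{equation}
where $\mu_V$ represents $V$.

\begin{theorem}[The connection at high energy]\label{thm:high}\leavevmode
\begin{enumerate}
\item On $\Q^\circ$, every limit measure is locally the product of $d\tau$ and a measure in the periods $I$.
\item Every energy density is either zero or a positive continuous function, which satisfies $\cE(\sigma')\leq e^{4d_\T(\sigma,\sigma')}\cE(\sigma)$ for all $\sigma,\sigma'\in\T$.
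\item For each generic $\cF$ there is a sequence tending weakly to zero in $\Zr$, whose limit measure is $\nu_\cF(\Psi)=\int\Psi(q_\cF(\tau))\,d\tau$. Its energy density is $\Ext(\cF)^2$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (1) and (2)]
Let $\hat\m$ be the image of $\m$ under $x\mapsto\zeta x$. Then $\nu(\Psi)=\hat\m(\Psi\circ q)$, and $\hat\m(V[\Psi\circ q])=0$ by lemma \ref{lem:slow}. Lemma \ref{lem:fast} holds for $\hat\m$, as scaling permutes the Hitchin fields. We put $X=X_{i\mu_V}$.

Let $\Psi$ be smooth and supported in a small conic chart of $\Q^\circ$. There we can write $I_l=\int_{\tilde\Sigma}\beta_l\wedge\re\alpha$, with fixed closed forms $\beta_l$ supported away from the zeros. Since $X$ preserves $q$, lemma \ref{lem:average} gives
$$V[\Psi\circ q]=(\partial_V\Psi)\circ q-X\Big(\sum_l\frac{\partial\Psi}{\partial I_l}\int\beta_l\wedge a_x\Big),$$
where $\partial_V$ is the derivative with $I$ fixed. The function in parentheses has degree three. It is bounded on the sphere bundle by \eqref{eq:a}, because $|\partial\Psi/\partial I_l|\leq C\|q\|^{3/2}$ and $|\beta_l|\leq C\|q\|^{-1/2}|\alpha|$. Its derivative along $X$ is bounded by the displayed equation. So lemma \ref{lem:fast} gives $\nu(\partial_V\Psi)=0$, which is (1).

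For (2) we take $\Psi=\chi\|q\|^2$ and use \eqref{eq:norm}. By \eqref{eq:a}, lemma \ref{lem:fast} applies to $\chi\|q\|\int\im\alpha\wedge a_x$, extended by zero to $\cN$. We obtain
\begin{equation}\label{eq:energy}
\nu\big(V[\chi]\,\|q\|^2\big)=4\,\nu\Big(\chi\|q\|\re\int\mu_Vq\Big).
\end{equation}
Thus $|V[\cE]|\leq4\|V\|\cE$ as measures, where $\|V\|$ is the Teichm\"uller norm. The mollifications of $\cE$ satisfy this inequality with $4+o(1)$ in place of $4$, uniformly on compact sets. We integrate it along paths and pass to the limit.
\end{proof}

We observe that (2) holds for any positive measure $\nu$ which satisfies \eqref{eq:energy}. Also, $\m$ is linear in the volume form on $\T$ which is used to define it. So the {\em function} $\cE$ does not depend on the coordinates, and the energy density of the sequence $\pi_t(\varphi)u_n$ is $\cE\circ\varphi^{-1}$.

\subsection{Wave Packets}

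To prove the last part of the theorem we need states with prescribed initial behaviour. We center the coordinates at a point of $\T$, and we choose the diffeomorphism of section \ref{sec:rep} so that it agrees with them near this point.

\begin{lemma}\label{lem:packet}
Let $x_0\in T^*M\setminus0$ and $p^0=p(0,x_0)$. For small $h>0$ there are regular states $u^h$ with $\|u^h\|\to1$, such that the sections $z_j=(h^2A_j-p_j^0)u^h$ satisfy
$$[z]_\epsilon\leq C(\epsilon+h^{1/4})\quad\text{and}\quad[h^2R^2u^h]_\epsilon\leq C\qquad\text{for }h\leq\epsilon\leq1.$$
\end{lemma}

\begin{proof}
Choose coordinates $y$ on $M$, in which $x_0=(0,\xi_0)$, and a local unitary frame of $\mathcal L^k$. By a wave packet we mean a section $h^{-N/4}a(y/\sqrt h)e^{i\xi_0\cdot y/h}$, with $a$ in a bounded subset of $C_c^\infty$. A differential operator of order two takes wave packets to $h^{-2}$ times wave packets. For $A_j(0)-h^{-2}p^0_j$ the factor is only $h^{-3/2}$.

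By flatness, the system $(\partial_j+iA_j-ih^{-2}p_j^0)w=0$ has a formal solution $\sum\tau^\gamma w_\gamma$, where $w_0$ is a given wave packet of norm one. By induction $h^{3|\gamma|/2}w_\gamma$ is a wave packet. We put
$$w=e^{-i\tau\cdot p^0/h^2}\sum_{|\gamma|\leq l}\tau^\gamma w_\gamma,\qquad\delta=h^{7/4}.$$
For $\tau\in B_{2\delta}$ we have $\|w(\tau)\|=1+O(h^{1/4})$ and $(h^2A_j-p_j^0)w=O(h^{1/2})$. Let $\theta\in C_c^\infty(B_{2\delta})$ be a standard cutoff, equal to one on $B_\delta$. Taylor's formula gives $\|\theta\HC_jw\|_\cY=O(h^{l/4-C})$, where the constant in the exponent does not depend on $l$.

Let $\chi$ be a standard bump function on $B_\delta$ with integral one, and let $u^h=\int U(a)(\chi w)\,da$. This is a regular state, and proposition \ref{pro:integrate} shows that on $B_\delta$
$$u^h-w=\sum_j\int\!\!\int_0^1a_j\,\chi(\cdot+a)\,U(ra)(\theta\HC_jw)\,dr\,da.$$
If $l$ is large, lemma \ref{lem:translate} gives $[R^2(u^h-w)]_\delta\leq Ch$. Hence $\|u^h\|\to1$ and $[z]_\delta\leq Ch^{1/2}$.

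By \eqref{eq:flat} we have $\HC_kz_j=h^2(\partial_jA_k)u^h$. So by proposition \ref{pro:integrate} the function $\|z(\tau)\|$ is locally in $H^1$, with gradient at most $Ch^2\|R^2u^h(\tau)\|$. Since $h^2\partial_ju^h=-i(z_j+p_j^0u^h)$, the estimate \eqref{eq:local} gives
\begin{equation}\label{eq:step}
[h^2R^2u^h]_{2\epsilon}\leq C(h^2\epsilon^{-2}+1+[z]_\epsilon).
\end{equation}
By the Poincar\'e inequality, it follows that
$$[z]_{2\epsilon}\leq(1+C\epsilon)[z]_\epsilon+C\epsilon+Ch^2/\epsilon.$$
We iterate this, starting from $\epsilon=\delta$. As $h^2/\delta=h^{1/4}$, we get the first bound, and \eqref{eq:step} then gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:high} (3)]
A general stable bundle has no nonzero nilpotent Higgs field \cite{L}. On its cotangent space, $q$ is a homogeneous polynomial map between spaces of the same dimension, which vanishes only at zero. It is therefore onto, and we can choose $x_0$ with $q(0,\zeta x_0)=q_\cF(0)$. The states $h^2u^h$ are bounded in $\Zr$ and tend to zero in $Z$. We let $\m$, $\nu$ and $\cE$ belong to a subsequence of them.

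Let $\chi_\epsilon\geq0$ be standard bump functions on $B_\epsilon$ with integral one. By lemma \ref{lem:packet} the measures $\chi_\epsilon\m$ are bounded. Let $\m_0$ be any weak limit of them as $\epsilon\to0$. From $h^2A_ju^h=p_j^0u^h+z_j$ we get $\m_0(p_jp_k)=p_j^0p_k^0$, so $p\in\bR p^0$ on the support of $\m_0$. If $B$ has order one and symbol $b$, then
$$\m(\chi_\epsilon|b|^2\,p\cdot p^0)=\lim\ip{\chi_\epsilon h^2B^*Bu^h,|p^0|^2u^h+p^0\cdot z}\geq-C\epsilon.$$
Hence $p$ is a nonnegative multiple of $p^0$ on that support. This proves that
\begin{equation}\label{eq:initial}
\nu(\chi_\epsilon\Psi)\to\Psi(q_\cF(0))\quad\text{as }\epsilon\to0
\end{equation}
for every continuous $\Psi$ of degree two.

By (1) and \eqref{eq:initial}, $\nu=\nu_\cF$ in a conic neighbourhood of $q_\cF(0)$. By (1) and the connectedness of $\T$, the same holds near $q_\cF(\tau)$ for every $\tau$. So $\nu-\nu_\cF$ is a nonnegative measure. It satisfies \eqref{eq:energy}, since $\nu_\cF$ does by \eqref{eq:gardiner}. Its energy density vanishes at $\tau=0$ by \eqref{eq:initial}, and hence everywhere by (2). Thus $\nu=\nu_\cF$.
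\end{proof}

Together with \eqref{eq:ker}, the theorem expresses the Teichm\"uller metric in terms of the connection. We have
\begin{equation}\label{eq:metric}
e^{4d_\T(\sigma,\sigma')}=\sup\frac{\cE(\sigma')}{\cE(\sigma)},
\end{equation}
where the supremum runs over all nonzero energy densities.

\section{Stretch factors and faithfulness}

We now have everything we need to prove Theorem \ref{thm:main}.

\begin{proof}[Proof of (1)]
Suppose that $\pi_t(\varphi)$ is a scalar. Then all energy densities are invariant under $\varphi$, so \eqref{eq:metric} gives $d_\T(\sigma,\varphi\sigma)=0$ for all $\sigma$. Since $g\geq3$, the image of $\varphi$ in $\Mod(\Sigma)$ is trivial. Hence $\varphi$ acts in each fibre of $\T\times\cH$ by a lift of its action on $M$. By proposition \ref{pro:integrate} this action is scalar in almost every fibre. It therefore preserves the supports of all sections, and so $\varphi$ is also the identity on $M$.
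\end{proof}

\begin{proof}[Proof of (2)]
Fix a ball $O$ around $\sigma$ and give $\Zr$ the norm of $H^1(O,\cH)$. For a sequence with defect measure $\m$ we have $\|u_n\|_{\Zr}^2\to\m(1_O|p|^2)$. Over $O$, the function $|p|$ is comparable to $\|q(\zeta x)\|$. By Theorem \ref{thm:high} (2), the limit is therefore comparable to $\cE(\sigma)$, with constants which do not depend on the sequence. Applying this also to $\pi_t(\varphi)u_n$, we see that $\lim\|\pi_t(\varphi)u_n\|_{\Zr}^2$ is comparable to $\cE(\varphi^{-1}\sigma)$, with the same constants.

The essential norm of an operator $T$ on a Hilbert space is the supremum of $\limsup\|Tu_n\|$ over all sequences of unit vectors tending weakly to zero. So $\|\pi_t(\varphi)\|_{\rm ess}^2$ is comparable to $\sup\cE(\varphi^{-1}\sigma)/\cE(\sigma)$, which equals $e^{4d_\T(\sigma,\varphi\sigma)}$ by \eqref{eq:metric}.
\end{proof}

\begin{proof}[Proof of (3)]
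By Bers \cite{B} we have $\inf_\sigma d_\T(\sigma,\varphi\sigma)=\log\lambda(\varphi)$. We apply this to $\varphi^n$ for a lower bound, and to $\varphi$ together with the triangle inequality for an upper bound, and get
$$\lim_n\frac1nd_\T(\sigma,\varphi^n\sigma)=\log\lambda(\varphi).$$
The operators $\pi_t(\varphi)^n$ and $\pi_t(\varphi^n)$ differ by a phase. So by (2), the essential spectral radius of $\pi_t(\varphi)$ on $\Zr$ is $\lambda(\varphi)^2\geq1$. Any point of the spectrum of larger modulus would be an eigenvalue. But $\Zr$ is a subspace of $Z$, where $\pi_t(\varphi)$ is unitary, so all eigenvalues have modulus one. The spectral radius is therefore $\lambda(\varphi)^2$.
\end{proof}

\end{document}
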